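\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mult}{mult}

\begin{document}
\title{Surfaces and fibrations of slope less than six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

In \cite{YZ}, Yuan and Zhang derived the slope inequality and the Severi inequality from a relative Noether inequality. The constant in all three is essentially $4$, and it is forced by double covers.

We show that covers of bounded degree are the only obstruction to raising $4$ to $6-\varepsilon$. This holds for every fibered surface, whatever its singular fibers are, and for every irregular surface. For regular surfaces we prove a weaker statement, under a hypothesis on rational curves. All surfaces are defined over $\CC$.

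\subsection{The diagonal inequality}

Let $C$ be a smooth projective curve of genus $g\ge 2$. Denote by $K_1,K_2$ the two pull-backs of $K_C$ to $C\times C$, and by $\Delta$ the diagonal. Put
$$
\tau(C)=\inf\{\eta>0:\ \eta(K_1+K_2)-\Delta\text{ is ample}\}.
$$
For a fibration $f:X\to B$ of a smooth projective surface over a curve, write $K_f=K_X-f^*K_B$ and $\chi_f=\deg f_*\cO_X(K_f)$. Our basic result is the following.

\begin{theorem}[Diagonal inequality]\label{diag}
Let $f:X\to B$ be a relatively minimal fibration of genus $g\ge2$. Let $F$ be any smooth fiber, and $\tau=\tau(F)$. Then
$$
K_f^2\ge\frac{6}{1+4\tau+12\tau^2}\,\chi_f .
$$
\end{theorem}

Non-reduced and multiple fibers are allowed. Semistable reduction does not help with them, because it can increase the ratio $K_f^2/\chi_f$.

\subsection{Idea of the proof: deforming the fibers away}

By Noether's formula, $2(K_X^2-6\chi(\cO_X))=K_X^2-c_2(X)$. This number governs the Euler characteristic of a high order neighborhood of the diagonal in $X\times X$. The singular fibers contribute to $H^1$ of that neighborhood, and the problem is to find at least as many sections to compensate.

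We deform a neighborhood of a fiber so that no compact curve survives. The fibration does not survive either. Products of sections from the two factors of $X\times X$ extend along this deformation, while the local $H^1$ is torsion. It follows that the span of the products has codimension at least the dimension of the local $H^1$.

Du and Ling \cite{DL} also read $K_X^2-c_2(X)$ on the diagonal. They treat the contribution of a normal singularity by generic projections and normalized blow-ups. That the curves on a minimal resolution can be deformed away is due to Bogomolov and de Oliveira \cite{BO}. We use a formal version of their idea which also applies to whole fibers.

\subsection{Slope inequality}

Xiao \cite{Xi} proved $K_f^2\ge(4-4/g)\chi_f$, as did Cornalba and Harris \cite{CH} in the semistable case. Larger constants are known for special types of fibers. Examples are $24(g-1)/(5g+1)$ for semistable trigonal fibrations \cite{SF}, and $6(g-1)/(g+1)$ for fibers of odd genus and maximal Clifford index \cite{Ko}.

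We prove that $\tau(C)$ is small unless $C$ is a cover of small degree of another curve (Theorem \ref{curves}). Together with Theorem \ref{diag}, this gives the following.

\begin{theorem}\label{slope}
For every $\varepsilon>0$ there is an integer $N$ with the following property. If $f:X\to B$ is a relatively minimal fibration of genus $g\ge2$ with $\chi_f>0$ and
$$
K_f^2\le(6-\varepsilon)\chi_f,
$$
then there is a dominant rational map of surfaces $X\dashrightarrow X'$ over $B$ of degree between $2$ and $N$.
\end{theorem}

The number $N$ is independent of $g$ and $B$. The constant $6$ is optimal, and $\varepsilon$ is needed. Indeed, a general pencil of plane curves of degree $d$ has slope $6(d-3)/(d-2)$, and its generic fiber has no map of degree between $2$ and $d-2$ onto a curve.

\subsection{Geography problems}

Let $X$ be a minimal surface of general type, with $K=K_X$ and $\chi=\chi(\cO_X)$. If the Albanese map is generically finite, then $K^2\ge4\chi$ by Pardini \cite{Pa}. If it is birational onto its image, then $K^2\ge5\chi$ by Barja, Pardini and Stoppino \cite{BPS}. Reid \cite{Re} conjectured $K^2\ge6\chi$ in this case, and Du and Ling \cite{DL} have just proved it, with a sharp additional term in the irregularity. The next theorem puts no condition on the degree or the image of the Albanese map.

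\begin{theorem}\label{irregular}
For every $\varepsilon>0$ there is an integer $N$ with the following property. If $X$ is an irregular minimal surface of general type with $K^2\le(6-\varepsilon)\chi$, then the Albanese map of $X$ factors through a dominant rational map of surfaces $X\dashrightarrow X'$ of degree between $2$ and $N$.
\end{theorem}

This contains the inequality conjectured by Reid. Smooth ample divisors in abelian threefolds show that $6$ is optimal here too.

A \emph{self-correspondence} of $X$ is an irreducible surface in $X\times X$, different from the diagonal, which dominates both factors. Its \emph{degree} is the larger of the degrees of the two projections; compare \cite{LM}. A rational map of degree $e\ge2$ gives a self-correspondence of degree less than $e$.

\begin{theorem}\label{general}
For every $\varepsilon>0$ there is an integer $N$ with the following property. Let $X$ be a minimal surface of general type with $K^2\le(6-\varepsilon)\chi$. Assume that the rational curves $C\subset X$ with $KC\le N$ either have negative definite intersection matrix, or all lie in fibers of one morphism onto a curve. Then $X$ has a self-correspondence of degree at most $N$.
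\end{theorem}

Rational curves may be singular here. The hypothesis is empty if $X$ has no rational curves. We have not been able to remove it, or to replace the correspondence by a map for regular surfaces. We make no attempt to optimize $N$ in any of the theorems.

\section{Proof of the diagonal inequality}

\subsection{Jets along the diagonal}\label{setup}

Let $X$ be a smooth projective surface, and $H$ an ample $\mathbb Q$-divisor on it. Let $m>0$ be sufficiently divisible. Denote by $I$ the ideal of the diagonal in $X\times X$, and put
$$
L=\cO_X(K+mH),\qquad J=(L\boxtimes L)/I^m(L\boxtimes L).
$$
Through the first projection, $J$ is a vector bundle on $X$ with graded pieces $\Sym^j\Omega_X\otimes L^2$ for $0\le j<m$. Summing the Riemann--Roch formulas for these pieces, we get
\begin{equation}\label{RR}
\chi(J)=\frac{m^4}{24}\left(K^2-c_2(X)+8KH+24H^2\right)+O(m^3).
\end{equation}

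Let $\varphi:X\to Y$ be a morphism of one of the following types.
\begin{itemize}
\item[(A)] It contracts a negative definite curve, on whose components $K$ has non-negative degree. Here $Y$ is a normal algebraic space \cite{Ar2}.
\item[(B)] It is a relatively minimal fibration of genus $g\ge2$, and $H\boxtimes H-\Delta$ is ample on $F\times F$ for a general fiber $F$.
\end{itemize}
In both cases, every nonzero effective divisor $Z$ supported in a fiber satisfies
\begin{equation}\label{neg}
KZ-Z^2>0.
\end{equation}
In case (B) this follows from Zariski's lemma and $g\ge2$.

Put $\pi=\varphi\times\varphi$, and let $\cI$ be the image of $\pi_*(L\boxtimes L)\to\pi_*J$. Note that $R^1\varphi_*L=0$ and $H^i(L)=0$ for $i>0$, by Kodaira vanishing and its relative form.

\begin{lemma}\label{generic}
The sheaves $\pi_*J/\cI$ and $R^1\pi_*J$ have finite support. Away from finitely many fibers, the local sections of $\varphi_*L$ surject onto $L/\mathfrak m_x^mL$ at every point $x$.
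\end{lemma}

\begin{proof}
This is clear in case (A). In case (B), filter by powers of the ideal $I_Y$ of the diagonal of $Y\times Y$. Over a general point of $Y$, the $j$-th graded piece of $J$ is
$$
(L\boxtimes L)|_{F\times F}\otimes\cO_{(m-j)\Delta}.
$$
It has no $H^1$, for degree reasons. The divisor $mH\boxtimes mH-(m-j)\Delta$ is ample on $F\times F$. Hence $H^0(F\times F,L\boxtimes L)$ surjects onto the sections of this piece. The first assertion follows.

Restricting $H\boxtimes H-\Delta$ to $\{x\}\times F$ gives $HF>1$. So $H^1(F,L(-ix))=0$ for $i\le m$. Filtering by powers of $\cO_X(-F)$ gives the second assertion.
\end{proof}

The main step is the following.

\begin{prop}\label{key}
We have $\chi(J)\ge\chi(\cI)$.
\end{prop}

\subsection{Deformations without curves}

Let $\Sigma$ be the support of a one-dimensional fiber $\varphi^{-1}(y)$. Let $U$ be the preimage of a small Stein neighborhood of $y$. Put $R_r=\CC[s]/(s^r)$.

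\begin{lemma}\label{deform}
Let $Z_0$ be an effective divisor supported on $\Sigma$. After shrinking $U$, there is a compatible system of flat deformations $(U_r,L_r)$ of $(U,L)$ over $R_r$ with the following property. No divisor $Z$ with $0<Z\le Z_0$ extends to a compatible system of subspaces of $U_r$ flat over $R_r$.
\end{lemma}

\begin{proof}
On each component of $\Sigma$ choose a small bidisc with coordinates $(z,w)$, in which $\Sigma$ is $w=0$. Take these bidiscs disjoint. If $U$ is small, the discs $z=0$ form a closed divisor $\Gamma\subset U$. It is ample on $Z_0$, so $H^1(Z_0,T_X(h\Gamma))=0$ for $h\gg0$. Hence $H^1(Z_0,T_X)$ is spanned by the \v Cech classes of vector fields $\theta_1,\dots,\theta_k$ on the bidiscs, with coefficients in $\CC[z^{-1},w]$.

Reglue the bidiscs along an annulus in $z$ by
$$
(z,w)\longmapsto(z,w)+\sum s_i\theta_i(z,w).
$$
Near $\Sigma$, this defines a smooth family of surfaces $U_{\mathbf s}$ over a small ball $S\subset\CC^k$.

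Fix $0<Z\le Z_0$. Let $\mathcal D$ be a small neighborhood of $[Z]$ in the relative Douady space \cite{Po}. Its points are compact divisors $Z'\subset U_{\mathbf s}$. We can assume the following.
\begin{itemize}
\item[(1)] The Kodaira--Spencer classes span $H^1(Z',T_{U_{\mathbf s}})$. This holds for $Z$. It persists by Nakayama's lemma, since $H^1$ commutes with base change in a family of curves.
\item[(2)] Every irreducible component $C$ of $Z'$ satisfies $KC-C^2>0$. Indeed, as $Z'$ tends to $Z$, such components subconverge to nonzero effective cycles on $\Sigma$, and \eqref{neg} applies.
\end{itemize}

We claim that the image of $\mathcal D$ in $S$ has measure zero. Otherwise, Sard's theorem gives a section of $\mathcal D\to S$ over an open set. At a general point of that set, a reduced irreducible component $C$ of $Z'$ deforms in every direction of $S$. So all Kodaira--Spencer classes map to zero in $H^1(C,\cO_C(C))$. The map $T_{U_{\mathbf s}}|_{Z'}\to\cO_C(C)$ has a cokernel of finite length, so it is surjective on $H^1$. Thus $H^1(C,\cO_C(C))=0$ by (1). But $\chi(\cO_C(C))=(C^2-KC)/2<0$ by (2). This proves the claim.

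There are finitely many $Z$. By Fubini's theorem, some line through $0\in S$ meets all the images in a set of measure zero. Let $s$ be a coordinate on it. Modulo $s^r$, the gluing map is defined everywhere outside $\Gamma$, so it gives a deformation $U_r$ of the whole of $U$. The bundle $L$ is trivial on the bidiscs and therefore extends.

A compatible system of extensions of $Z$ would be a formal section of $\mathcal D$ over this line. By Artin's approximation theorem \cite{Ar1} there would be a convergent one, contrary to the choice of the line.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

By Lemma \ref{generic},
$$
\chi(J)=\chi(\cI)+\operatorname{length}(\pi_*J/\cI)-\operatorname{length}(R^1\pi_*J).
$$
We compare the two lengths at a point $y$. We may assume that the fiber is a curve, and we keep the notation $\Sigma$, $U$.

We have $\pi_*(L\boxtimes L)=\varphi_*L\boxtimes\varphi_*L$, and functions on $Y\times Y$ modulo $I_Y^m$ are locally finite sums of products. So, for $U$ small, the sections of $\cI$ form the span $\Pi\subset H^0(U,J)$ of the products $u\boxtimes u'$ with $u,u'\in H^0(U,L)$. We need to prove
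\begin{equation}\label{local}
\dim H^0(U,J)/\Pi\ge h^1(U,J).
\end{equation}
Note that $H^1(U,L)=0$, and that coherent sheaves on $U$ have no $H^2$.

By Lemma \ref{generic}, after shrinking $U$ there are $u_1,\dots,u_n\in H^0(U,L)$ such that the cokernel $\cT_1$ of
$$
L^{\oplus n}\longrightarrow J,\qquad (v_i)\longmapsto\sum v_i\boxtimes u_i
$$
is supported on $\Sigma$. Choose $Z_0$ such that $\cO_U(-Z_0)$ lies in the zeroth Fitting ideal of $\cT_1$. Take $(U_r,L_r)$ from Lemma \ref{deform}, and define $J_r$ on $U_r$ using the diagonal relative to $R_r$. Since $H^1(U,L)=0$, every section of $L$ lifts compatibly to all $U_r$. Lift the $u_i$, and let $\cT_r$ be the cokernel of $L_r^{\oplus n}\to J_r$. The image of this map has no $H^1$, so
$$
H^1(U_r,J_r)=H^1(U_r,\cT_r).
$$

We claim that the dimension of this space is constant for $r\gg0$. The Fitting ideals of the $\cT_r$ define a compatible system of projective $R_r$-schemes of dimension at most one, on which $L_r$ is ample. By Grothendieck's existence theorem, they come from a projective scheme $V$ over $\CC[[s]]$, and the $\cT_r$ come from a coherent sheaf $\cT$ on $V$. Moreover,
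$$
H^1(\cT_r)=H^1(V,\cT)/s^rH^1(V,\cT).
$$
Suppose that the generic fiber of $V$ contains an integral curve. Its closure is flat over $\CC[[s]]$, reduced, and of pure dimension two. The completed local rings of the system $(U_r)$ are regular of dimension three, so the closure is defined in each of them by one equation. Its special fiber is then a divisor $0<Z\le Z_0$, which contradicts Lemma \ref{deform}. Hence the generic fiber of $V$ is finite, and $H^1(V,\cT)$ has finite length. The claim follows.

The sequence $0\to J_r\xrightarrow{\,s\,}J_{r+1}\to J\to0$ gives
$$
H^0(J_{r+1})\to H^0(J)\to H^1(J_r)\to H^1(J_{r+1})\to H^1(J)\to0 .
$$
By the claim, for $r\gg0$ the image of the first map has codimension exactly $h^1(U,J)$. This image contains $\Pi$, because sections of $L$ lift. This proves \eqref{local} and the proposition.\qed

\subsection{Proof of Theorem \ref{diag}}

Take a rational number $\eta>\tau(F)$ and an ample $\mathbb Q$-divisor $A_0$, and put $H=\eta K_f+A_0$. It is ample, since $K_f$ is nef. Ampleness is an open condition in families, so $f$ is of type (B). Write $b=g(B)$.

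Since $H^1(B,f_*L)=0$, every quotient bundle of $f_*L$ has slope at least $b-1\ge-1$. A tensor product of nef bundles is nef. Hence every quotient bundle of $f_*L\otimes f_*L$ has slope at least $-2$.

The sheaf $I_B^j\cI/I_B^{j+1}\cI$ is a quotient of $f_*L\otimes f_*L\otimes\omega_B^j$. By the proof of Lemma \ref{generic}, its rank is
$$
r_j=\sum_{i<m-j}h^0(F,\omega_F^i\otimes L^2)=(g-1)(m-j)^2+2m(m-j)HF+O(m).
$$
Therefore
$$
\chi(\cI)\ge\sum_{j<m}r_j\bigl(j(2b-2)-1-b\bigr)=\frac{m^4}{24}(2b-2)(2g-2+8HF)+O(m^3).
$$
Put $e_f=c_2(X)-(2b-2)(2g-2)$, so that
$$
K^2-c_2(X)=K_f^2-e_f+(2b-2)(2g-2).
$$
Proposition \ref{key} and \eqref{RR} now give
$$
K_f^2-e_f+8K_fH+24H^2\ge0 .
$$
Let $A_0\to0$ and $\eta\to\tau$. We obtain $e_f\le(1+8\tau+24\tau^2)K_f^2$. Since $12\chi_f=K_f^2+e_f$, the theorem follows.\qed

\section{Slope inequality}

In this section we prove Theorem \ref{slope}. It rests on the following result on curves.

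\begin{theorem}\label{curves}
For every rational number $0<\eta\le1/2$ there is an integer $N$ with the following property. Let $C$ be a smooth, projective, geometrically connected curve of genus $g>N$ over a field $k$ of characteristic zero. If $\eta(K_1+K_2)-\Delta$ is not ample, then there is a $k$-morphism $C\to C'$ of degree between $2$ and $N$ onto a curve.
\end{theorem}

A correspondence of bounded degree usually generates an infinite equivalence relation; see \cite{Be,Kr}. We will show that it generates a finite one if it has many fixed points.

\subsection{Curves with many fixed points}

We work over $\bar k$. Put $u=2g-2$, and assume $u\ge4/\eta^2$. The class $\eta(K_1+K_2)-\Delta$ has square $2\eta^2u^2-4\eta u-u>0$. It has positive degree on $\Delta$ and on the fibers of both projections. If it is not ample, Nakai's criterion gives an irreducible curve $Z_i\ne\Delta$, of degrees $d_i,d_i'>0$ over the two factors, such that
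\begin{equation}\label{fixed}
Z_i\Delta\ge\eta u(d_i+d_i').
\end{equation}

\begin{lemma}\label{degree}
There are finitely many such curves. Their union $Z$ is symmetric, and its degree $d$ over each factor is at most $\eta^{-2}$.
\end{lemma}

\begin{proof}
It suffices to bound the degree $d$ of any finite symmetric union $Z$ of such curves. By adjunction, $Z_i^2\ge-u(d_i+d_i')$. So $Z^2\ge-2du$, while $Z\Delta\ge2\eta du$. The Hodge index theorem gives
$$
u(4\eta^2d^2-2d)\le(Z+2\eta d\Delta)^2\le2(d+2\eta d)^2\le8d^2\le2u\eta^2d^2 .
$$
Hence $\eta^2d\le1$.
\end{proof}

\subsection{A concave function}

Let $\mathbb K$ be an algebraic closure of $\bar k(C)$, and let $x\in C(\mathbb K)$ be the tautological point. Finitely many non-constant points $w\in C(\mathbb K)$, together with $x$, can be viewed as morphisms from one smooth projective curve $T$ to $C$. Let $\Gamma_w\subset T\times C$ be the graph of $w$.

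We divide all intersection numbers by $\deg x$, so that they do not depend on $T$. With $h(w)=\deg w/\deg x$, we have $\Gamma_w^2=-uh(w)$. For each $w$, some $\bar k$-automorphism of $\mathbb K$ takes $x$ to $w$. It multiplies all these numbers by $h(w)$.

For a finitely supported function $p\ge0$ on the non-constant points, define
$$
\Phi(p)=\sum_{w\ne w'}\min(p(w),p(w'))\,\Gamma_w\Gamma_{w'}-u\sum_wp(w)h(w).
$$
This function is concave and homogeneous of degree one, hence superadditive. On the characteristic function of a finite set $F$, its value is $\Phi(F)=(\sum_{w\in F}\Gamma_w)^2$. In general,
\begin{equation}\label{layers}
\Phi(p)=\int_0^\infty\Phi(\{p>\lambda\})\,d\lambda .
\end{equation}
Thus $\Phi$ is the Lov\'asz extension \cite{Lo} of the self-intersection. The Hodge index theorem gives $\Phi(F)\le2|F|\sum_{w\in F}h(w)$, so
\begin{equation}\label{upper}
\Phi(p)\le2\,|\operatorname{supp}p|\sum_wp(w)h(w).
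\end{equation}

For a reduced curve $S\subset C\times C$ containing no fiber of either projection, put $S(w)=\{w':(w,w')\in S\}$.

\begin{lemma}\label{gain}
For every non-constant $y\ne x$, the sets $F=S(x)$ and $F'=S(y)$ satisfy
$$
\Phi(F\cup F')+\Phi(F\cap F')\ge\Phi(F)+\Phi(F')+|F\,\triangle\,F'|\;\Gamma_x\Gamma_y .
$$
\end{lemma}

\begin{proof}
Let $G$, $P$, $Q$ be the sums of the graphs over $F\cap F'$, $F\setminus F'$, $F'\setminus F$ respectively. Then
$$
\Phi(F\cup F')+\Phi(F\cap F')-\Phi(F)-\Phi(F')=2PQ.
$$
Let $T_0\subset T$ be the finite subscheme on which $x=y$. The divisors $P+G$ and $Q+G$ are the pull-backs of $S$ by $x$ and by $y$. So they have the same restriction to $T_0\times C$. All these divisors are flat over $T$, so their restrictions are Cartier divisors, and we can cancel $G$. Thus $P$ and $Q$ agree over $T_0$.

It follows that each graph in $P$ meets $Q$ at least along its copy of $T_0$. Hence $PQ\ge|F\setminus F'|\,\Gamma_x\Gamma_y$. Since $|F|=|F'|$, this is the assertion.
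\end{proof}

\subsection{Proof of Theorem \ref{curves}}

Let $Z$ be as in Lemma \ref{degree}. Join each $w$ to the $d$ points of $Z(w)$, and let $\Omega$ be the connected component of $x$ in this graph. The degree of $Z$ over the second factor is also $d$, so
\begin{equation}\label{harmonic}
\sum_{y\in Z(w)}h(y)=d\,h(w).
\end{equation}
Choose $n$, depending only on $\eta$, such that $\eta^3\sum_{j<n}1/(2j+1)>2$. Assume $g-1\ge(\eta^{-2}+1)^n$. We claim that $\Omega$ has no point at distance $2n$ from $x$.

Consider the random walk which stays in place with probability $1/2$, and otherwise moves to a uniformly chosen neighbor. Let $p_j^w$ be its distribution after $j$ steps from $w$. Then
$$
p_{j+1}^x=\frac1{2d}\sum_{y\in Z(x)}(p_j^x+p_j^y),\qquad \Phi(p_j^y)=h(y)\Phi(p_j^x).
$$
Each level set of $p_j^x$ is stable under the Galois group of $\mathbb K/\bar k(C)$. So it has the form $S(x)$, and the corresponding level set of $p_j^y$ is $S(y)$. Also, $\Gamma_x\Gamma_y=Z_i\Delta/d_i\ge\eta u$ for $y\in Z_i(x)$. By superadditivity, \eqref{layers} and Lemma \ref{gain},
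\begin{align*}
\Phi(p_j^x+p_j^y)&\ge\Phi(\max(p_j^x,p_j^y))+\Phi(\min(p_j^x,p_j^y))\\
&\ge\Phi(p_j^x)+\Phi(p_j^y)+\eta u\,\|p_j^x-p_j^y\|_1 .
\end{align*}
Summing over $y$ and using \eqref{harmonic}, we get
$$
\Phi(p_{j+1}^x)\ge\Phi(p_j^x)+\frac{\eta u}{2d}\max_{y\in Z(x)}\|p_j^x-p_j^y\|_1 .
$$

Suppose the claim is false. For $j<n$, take a point $w$ at distance $2j+1$ from $x$. Then $p_j^x$ and $p_j^w$ have disjoint supports, so their $\ell^1$-distance is $2$. Every edge of a shortest path from $x$ to $w$ is the image of an edge at $x$ under an automorphism of $\mathbb K$. So the maximum above is at least $2/(2j+1)$. Since $\Phi(p_0^x)=-u$, it follows that
$$
\Phi(p_n^x)\ge-u+\eta^3u\sum_{j<n}\frac1{2j+1}>u .
$$
On the other hand, \eqref{upper} and \eqref{harmonic} give $\Phi(p_n^x)\le2(d+1)^n\le u$. This contradiction proves the claim. Thus $2\le|\Omega|\le(d+1)^{2n}$.

Consider the subfield of $\bar k(C)$ of functions which are constant on $\Omega$. It is a proper subfield, since $|\Omega|\ge2$. For $\psi\in\bar k(C)$, the elementary symmetric functions of the $\psi(w)$, $w\in\Omega$, belong to it. So its index is at most $|\Omega|$. Finally, $Z$ is stable under the Galois group of $\bar k/k$, so the subfield descends to $k$. This gives $C\to C'$.\qed

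\medskip
We record one feature of the construction.
\begin{itemize}
\item[$(*)$] A morphism $a$ from $C$ to a variety factors through $C'$ if $a(x)=a(y)$ on every curve $Z_i$ satisfying \eqref{fixed}.
\end{itemize}

\subsection{Proof of Theorem \ref{slope}}

Choose a rational number $0<\eta\le1/2$ such that
\begin{equation}\label{eta}
\frac6{1+4\eta+12\eta^2}>6-\varepsilon .
\end{equation}
Let $C$ be the generic fiber, a curve over $\CC(B)$. By Theorem \ref{diag}, the class $\eta(K_1+K_2)-\Delta$ is not ample on $C\times C$. If $g$ is large in terms of $\eta$, apply Theorem \ref{curves}. Otherwise, a pencil in $|K_C|$ gives a map $X\dashrightarrow B\times\mathbb P^1$ of degree between $2$ and $2g-2$.\qed

\section{Irregular surfaces}

We prove Theorem \ref{irregular}. Let $a:X\to A$ be the Albanese map, and $q=\dim A$. We may assume $\varepsilon<6$.

\subsection{Surfaces with Albanese pencils}

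Suppose that $a(X)$ is a curve. We get a fibration $f:X\to B$ of genus $g\ge2$ with $b=g(B)\ge1$. We have
$$
K^2=K_f^2+8(g-1)(b-1),\qquad\chi=\chi_f+(g-1)(b-1).
$$
Since $K_f^2\ge0$ and $\chi>0$, the hypothesis implies $\chi_f>0$ and $K_f^2\le(6-\varepsilon)\chi_f$. Now Theorem \ref{slope} applies.

\subsection{Surfaces of maximal Albanese dimension}

Suppose that $a$ is generically finite, of degree $e$ onto its image. We use Pardini's covering trick \cite{Pa}. Let $\ell>e$ be a large prime, and let $a_\ell:X_\ell\to A$ be the base change of $a$ by multiplication by $\ell$. Then $X_\ell$ is a connected \'etale cover of $X$ of degree $\ell^{2q}$.

Fix a very ample divisor $\Theta$ on $A$, and put $M=a_\ell^*\Theta$. Then
$$
M^2=\ell^{2q-4}(a^*\Theta)^2,\qquad K_{X_\ell}M=\ell^{2q-2}K\cdot a^*\Theta>0 .
$$
Blow up the base points of a general pencil pulled back from $|\Theta|$. We get a relatively minimal fibration $f$ over $\mathbb P^1$ with $2g-2=K_{X_\ell}M+M^2$ and
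$$
K_f^2=\ell^{2q}K^2-M^2+8(g-1),\qquad\chi_f=\ell^{2q}\chi+g-1 .
$$
As $\ell\to\infty$, the genus tends to infinity and the slope tends to $K^2/\chi$. Take $\eta$ as in \eqref{eta}. For large $\ell$, Theorems \ref{diag} and \ref{curves} give a morphism $C\to C'$ of degree between $2$ and $N$, where $C$ is the generic fiber.

Let $Z_i$ be a curve satisfying \eqref{fixed}. Suppose that $a_\ell(x)\ne a_\ell(y)$ at a general point of it. Then for suitable sections $s,s'$ of $\Theta$, the section $s(x)s'(y)-s'(x)s(y)$ vanishes on $\Delta$ but not on $Z_i$. Hence $Z_i\Delta\le(d_i+d_i')M^2$. This contradicts \eqref{fixed}, since $M^2<\eta(2g-2)$ for large $\ell$. By $(*)$, the map $a_\ell$ factors through $C'$.

We have found a field between $\CC(a_\ell(X_\ell))$ and $\CC(X_\ell)$, whose index in the latter is between $2$ and $N$. The extension $\CC(a_\ell(X_\ell))/\CC(a(X))$ is Galois of degree a power of $\ell$. The Galois closure of $\CC(X)/\CC(a(X))$ has degree dividing $e!$. So these two extensions are linearly disjoint, and our field comes from a field between $\CC(a(X))$ and $\CC(X)$ of the same index. This completes the proof of Theorem \ref{irregular}.\qed

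\section{Surfaces whose rational curves can be contracted}

In this section we prove Theorem \ref{general}. Fix an integer $t\ge2$ such that $\eta=1/t$ satisfies \eqref{eta}, and put $\nu=10^6t^4$. Suppose that $X$ has no self-correspondence of degree at most $N$, where $N$ is large in terms of $t$. We will derive a contradiction.

\subsection{Reductions}

If $K^2\le2\nu^2$, a general net in $|5K|$ gives a map to $\mathbb P^2$ of degree $25K^2$. So $K^2>2\nu^2$.

Suppose that $X$ is covered by irreducible curves $C$ with $KC\le\nu$. Then $C^2=0$ by the Hodge index theorem. The curves are therefore fibers of a fibration, and the canonical system of the generic fiber gives a map of degree between $2$ and $\nu$. So there is no such family.

By Ein and Lazarsfeld \cite{EL}, a general member $(C,x)$ of a family of pointed irreducible curves covering $X$ satisfies $C^2\ge\mu(\mu-1)$, where $\mu=\mult_xC$. If $KC\le\nu\mu$, the Hodge index theorem gives $C^2<\mu^2/2$. This forces $\mu=1$, which was just excluded. Hence in every such family
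\begin{equation}\label{seshadri}
KC>\nu\mult_xC .
\end{equation}
In particular, let $X^\circ$ be the set of points outside the $(-2)$-curves at which the Seshadri constant of $K$ is at least $\nu$. It contains all very general points.

By hypothesis, there is a contraction or a fibration $\varphi:X\to Y$ which contracts every rational curve with $KC\le t$. Put $H=K/t+A_0$, where $A_0$ is any ample $\mathbb Q$-divisor. A contraction is of type (A). A fibration is of type (B), by Theorem \ref{curves} and the argument for small genus in the proof of Theorem \ref{slope}. We use the notation of \S\ref{setup}.

Let $W$ be the blow-up of $X\times X$ along the diagonal, with exceptional divisor $E=\mathbb P(\Omega_X)$. Put
$$
D=H\boxtimes H-E,
$$
and write $\pi$ also for the map $W\to Y\times Y$. Then $D$ is $\pi$-ample away from finitely many fibers. In case (B), this holds because a general fiber over the diagonal is the union of $F\times F$ and $\mathbb P(\Omega_X|_F)$, and $\Omega_X|_F$ is nef.

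\subsection{Sections vanishing along the diagonal}

The system $|5K|$ is free, and is an embedding outside the $(-2)$-curves. Hence $T_X(11K)=\Omega_X(10K)$ is generated by its sections outside these curves.

\begin{lemma}\label{big}
The divisor $D$ is big on every irreducible subvariety $T\subset W$ of the following kinds:
\begin{itemize}
\item[(1)] $W$ and $E$;
\item[(2)] the strict transform of $C\times X$, where $KC>0$;
\item[(3)] any $T\not\subset E$ which dominates both factors.
\end{itemize}
\end{lemma}

\begin{proof}
Put $M_k=H^0(kK)$. Let $V_k\subset M_k\otimes M_k$ consist of the sections vanishing to order at least $2tk$ along the diagonal. Since $\Omega_X$ embeds in $\cO_X(11K)^{\oplus2}$, for $k\gg0$ we have
\begin{equation}\label{codim}
\operatorname{codim}V_k\le\sum_{j<2tk}(j+1)\,h^0((2k+11j)K)\le600\,t^4K^2k^4 .
\end{equation}

(1) We have $\dim M_k\sim K^2k^2/2$, so $V_k\ne0$ for $k\gg0$. Thus for some $t'\ge2t$, the divisor $K\boxtimes K-t'E$ is $\mathbb Q$-linearly equivalent to an effective divisor not containing $E$. Since $K$ is semiample, the same holds for all smaller $t'\ge0$. For small rational $\delta>0$,
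\begin{equation}\label{split}
D=\frac1t\bigl(K\boxtimes K-t(1-\delta)E\bigr)+\bigl(A_0\boxtimes A_0-\delta E\bigr),
\end{equation}
and the second summand is ample. This proves (1).

(2) Let $\widetilde C$ be the normalization of $C$. On $\widetilde C\times X$, the divisor $kH\boxtimes kH$ has $k^3(HC)H^2/2+O(k^2)$ sections. The number of conditions for vanishing to order $k$ along the graph of $\widetilde C\to X$ is at most
$$
\sum_{j<k}(j+1)(11j\,KC+2k\,HC+1)\le(4t+1)(HC)k^3+O(k^2).
$$
Since $H^2\ge K^2/t^2>8t+2$, this proves (2).

(3) Suppose that $D|_T$ is not big. By \eqref{split}, $T$ lies in the stable base locus of $K\boxtimes K-tE$. We differentiate sections, in the manner of \cite{EKL}.

Let $(x,y)\in T$, with $x\ne y$ both in $X^\circ$. Let $\sigma\in V_k$ have order $\mu$ at $(x,y)$. Take a section $s$ of $5K\boxtimes5K$ not vanishing there, and a vector field $v$ on $X\times X$ with values in $11K\boxtimes11K$. Then
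$$
s\,v(\sigma)-\frac k5\,\sigma\,v(s)
$$
is a well-defined section of $(k+16)K\boxtimes(k+16)K$. Its order along the diagonal is smaller than that of $\sigma$ by at most one. If $\mu>0$, its order at $(x,y)$ is $\mu-1$ for suitable $v$. After $\mu$ steps we get a section not vanishing at $(x,y)$. Therefore $2tk-\mu<t(k+16\mu)$, and $\mu>k/17$.

Let $y$ be very general, and suppose that the fiber $T_y$ contains $\nu$ points of $X^\circ\setminus\{y\}$. On the blow-up of these points, with exceptional curves $e_i$, the divisor $K-\sum e_i$ is nef. By Kawamata--Viehweg vanishing, $M_k$ separates jets of order $\lfloor k/17\rfloor$ at them for $k\gg0$. So the subspace $\{\sigma(\cdot,y):\sigma\in V_k\}$ has codimension at least $\nu k^2/578$ in $M_k$.

A complement $M'$ of this subspace remains a complement for $y$ in an open set. Hence $(M'\otimes M_k)\cap V_k=0$, and
$$
\operatorname{codim}V_k\ge\frac{\nu k^2}{578}\dim M_k .
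$$
This contradicts \eqref{codim}. So $T$ is a surface of degree less than $\nu$ over the second factor, and by symmetry over the first. It is then a self-correspondence of degree less than $\nu$, contrary to our assumption.
\end{proof}

\subsection{Vanishing of the second cohomology}

The next proof adapts Brown's argument for big $q$-ample line bundles \cite{Br}.

\begin{prop}\label{vanishing}
For every coherent sheaf $\cG$ on $W$ and all large divisible $m$,
$$
H^2(Y\times Y,\pi_*(\cG(mD)))=0.
$$
\end{prop}

\begin{proof}
Fix an integral multiple $\Lambda$ of $D$, and an ample divisor $A=A_1\boxtimes A_1-E$ with $A_1$ ample. Call $\cG$ \emph{good} if
$$
H^2(\pi_*(\cG(j\Lambda+lA)))=0\qquad\text{for all }j,l\ge0\text{ with }j+l\gg0 .
$$
In this range, the sheaves $R^1\pi_*$ have finite support. Kernels and cokernels of finite length do not affect $H^2$. So an extension of good sheaves is good.

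Call an irreducible subvariety $T$ good if every line bundle on $T$ is good. Every coherent sheaf has a filtration by line bundles on subvarieties of its support. So it suffices to show that every $T$ is good, and we use induction on $\dim T$. Each of the following conditions is sufficient.

\smallskip
(i) \emph{$\dim\pi(T)\le1$.} This is clear.

\smallskip
(ii) \emph{$D|_T$ is big.} Write $(c\Lambda-A)|_T\sim T'$, with $T'$ an effective Cartier divisor. Write $j=qc+r$ with $0\le r<c$. Given a line bundle $\cG$ on $T$, consider the increasing sequence
$$
\cG\bigl((ic+r)\Lambda+(q+l-i)A\bigr),\qquad i=0,\dots,q .
$$
The first term has the required vanishing by Serre's theorem. The successive quotients are the same twists of $\cG|_{T'}$, which is good by induction. So the last term has the required vanishing.

\smallskip
(iii) \emph{$\pi(T\cap E)$ is finite.} Up to finite length, our sheaf is the direct image of a fixed sheaf on $X\times X$, twisted by multiples of the ample divisors $H\boxtimes H$ and $A_1\boxtimes A_1$. Serre's theorem applies.

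\smallskip
(iv) \emph{$T$ and $\pi(T)$ are surfaces, and a resolution $\widetilde T$ has a nef class $P$ with $DP>0$ which is zero on all curves contracted by $\pi$.} A line bundle on $T$ contains the direct image of a line bundle on $\widetilde T$, with quotient of smaller dimension. So we can work on $\widetilde T$. Let $\mathcal M$ be a line bundle on it. Apply Serre duality on the Stein factorization of $\widetilde T\to\pi(T)$. If $H^2(\pi_*\mathcal M)\ne0$, we get a nonzero rational section of $\omega_{\widetilde T}\otimes\mathcal M^{-1}$ with poles only on contracted curves. Then $\mathcal MP\le K_{\widetilde T}P$. This fails after twisting $\mathcal M$ by $j\Lambda+lA$ with $j+l\gg0$.

\smallskip
It remains to check one of these conditions for each $T$. By (i) and (ii), we can assume that $\dim\pi(T)\ge2$ and that $T$ is not covered by Lemma \ref{big}.

Suppose that $T\subset E$. Then $T$ is a surface dominating $X$, and $\varphi$ is of type (A). Let $K'$ be the numerical pull-back of $\varphi_*K$. The difference $K'-K$ is effective, so $K'$ is nef and big. We have $D|_E=\cO_E(1)+2H$. By Miyaoka's theorem \cite{Mi}, $\Omega_X$ is nef on a general curve in a large multiple of any ample class. Passing to the limit, we get $\cO_E(1)\cdot K'\cdot T\ge0$. So the pull-back of $K'$ satisfies (iv).

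Now suppose that $T\not\subset E$. By symmetry, we can assume that its image in the first factor is not $X$. If $\varphi$ maps that image to a point, then (iii) holds. Otherwise the image is a curve $C$ which is not contracted. In particular $KC>0$, so $T$ is a surface by Lemma \ref{big}(2). Let $P$ be the pull-back of a general point $c\in C$. There are three cases.
\begin{itemize}
\item $T$ dominates the second factor. The components $G\subset\{c\}\times X$ of $P$ move in families covering $X$. By \eqref{seshadri}, $DG=HG-\mult_cG>0$. So (iv) holds.
\item $T$ lies over $C\times C'$, where $C'\ne C$, or where $C'=C$ and $HC>1$. Then $DP>0$, and (iv) holds.
\item $T$ lies over $C\times C$ with $HC\le1$. Then $KC\le t$. Since $C$ is not contracted, its normalization $\widetilde C$ has positive genus. Replace $P$ by the pull-back of an ample class under the difference map $\widetilde C\times\widetilde C\to\operatorname{Jac}(\widetilde C)$. Then $EP=0$, so $DP>0$, and (iv) holds.
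\end{itemize}
This finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{general}}

There is an exact sequence
$$
0\longrightarrow\pi_*\cO_W(K\boxtimes K+mD)\longrightarrow\pi_*(L\boxtimes L)\longrightarrow\cI\longrightarrow0 ,
$$
whose middle term has no higher cohomology. By Proposition \ref{vanishing}, $H^1(\cI)=0$ for large divisible $m$. The support of $\cI$ has dimension at most two, so $\chi(\cI)\ge0$. Proposition \ref{key} and \eqref{RR} give
$$
K^2-c_2(X)+8KH+24H^2\ge0 .
$$
Let $A_0\to0$, and use Noether's formula. We obtain
$$
K^2\ge\frac{6}{1+4/t+12/t^2}\,\chi>(6-\varepsilon)\chi ,
$$
which is the desired contradiction.\qed

\end{document}
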